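\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\re}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\epsilon}
\newcommand{\lmd}{\lambda}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cond}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{exm}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Optimality Conditions and the Flag Algebra Hierarchy]
{Optimality Conditions and Finite Convergence of the Flag Algebra Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flag algebra method bounds the Tur\'an density of a hypergraph by a
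sequence of semidefinite programs. We use optimality conditions at the
extremal constructions to study when this sequence is exact at a finite
order. We prove two results.
i) For every $k\geq 4$, no order gives the value $1-4/(k-1)^2$ that Tur\'an
conjectured for the complete $3$-graph on $k$ vertices: the bound of order
$N$ exceeds it by at least $c_kN^{-24}$. In particular, the plain flag
algebra method cannot prove the tetrahedron conjecture. The same holds for
$K_4^-$ and its conjectured density $2/7$.
ii) The sequence is exact at a finite order whenever the problem is degree
stable with respect to a pattern whose optimal weights are unique, positive
and satisfy the second order sufficiency condition. This applies to the Fano
plane.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cF$ be a finite family of $3$-uniform hypergraphs ($3$-graphs), each
with at least one edge. Consider the extremal problem
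\begin{equation}\label{turan}
\left\{\begin{array}{rl}
\max & |E(G)|\big/\binom n3\\
s.t. & G \text{ is a $3$-graph on $n$ vertices},\\
     & G \text{ contains no member of } \cF.
\end{array}\right.
\end{equation}
As $n\to\infty$, its optimal value decreases to the \emph{Tur\'an density}
$\pi(\cF)$. Let $K_k$ be the complete $3$-graph on $k$ vertices. Tur\'an
conjectured that
\begin{equation}\label{conj}
\pi(K_k)=1-\frac{4}{(k-1)^2}\qquad(k\geq4).
\end{equation}
The case $\pi(K_4)=5/9$ is the \emph{tetrahedron conjecture}. See Keevash
\cite{Kee} for a survey.

The main general tool for upper bounds on $\pi(\cF)$ is Razborov's flag
algebra method \cite{Raz07}. It can be described as follows. For a finite set
$V$, let $\Omega_V$ be the set of $\cF$-free $3$-graphs on $V$. Let $e(G)$ be
$1$ if $\{1,2,3\}$ is an edge of $G$, and $0$ otherwise. A \emph{square} is a
function
\begin{equation}\label{square}
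G\ \mapsto\ g(G[S\cup T])\,g(G[S\cup T']),
\end{equation}
where $S,T,T'$ are disjoint sets, $T'$ is identified with $T$ by a bijection,
and $g$ is a real function on $\Omega_{S\cup T}$. The choice $T=\emptyset$
shows that every nonnegative function is a square. Write $\operatorname{sym}$
for the average over all relabelings of the vertices. For $N\geq3$, the
\emph{flag algebra bound of order $N$} is
\begin{equation}\label{flag}
\rho_N(\cF):=\inf\ \rho\quad s.t.\quad
\begin{array}{l}
\rho-\operatorname{sym}e=\operatorname{sym}\sigma\ \text{ on }\Omega_{\{1,\ldots,N\}},\\
\sigma\text{ is a sum of squares.}
\end{array}
\end{equation}
This is the usual semidefinite program, with all types and flags that fit on
$N$ vertices. It is known as the \emph{plain} flag algebra method, or the
semidefinite method \cite{FV}. The numbers $\rho_N(\cF)$ are nonincreasing,
and they lie between $\pi(\cF)$ and the value of \eqref{turan} for $n=N$.
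Hence $\rho_N(\cF)\to\pi(\cF)$. We say that the hierarchy has \emph{finite
convergence} if $\rho_N(\cF)=\pi(\cF)$ for some $N$.

Many Tur\'an densities have been found from \eqref{flag} with $N\leq7$
(cf.~\cite{FV}). The best known problems are not among them. For the
tetrahedron, Razborov \cite{Raz10} obtained $0.561666$ at order $6$, and he
obtained exactly $5/9$ when one more induced subgraph is forbidden. Baber
\cite{Bab} lowered the first number to $0.5615$ by a variant of the method.
For $K_4^-$, the $3$-graph with four vertices and three edges, the conjectured
density is $2/7$, which comes from a construction of Frankl and F\"uredi
\cite{FF}. The computed bounds are near $0.287$ \cite{BT,FV}. The limits of
such computations are discussed in \cite{FV}. It is known that some true
inequalities between graph densities have no proof by squares, by Hatami and
Norine \cite{HN} and by Blekherman, Raymond, Singh and Thomas \cite{BRST}.
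These results do not concern the problems above. To our knowledge, it has been
open whether a large enough order in \eqref{flag} would prove \eqref{conj},
even for one value of $k$. We show that the answer is no for every $k\geq4$.

Our approach comes from polynomial optimization. Nie \cite{Nie} showed that
finite convergence of Lasserre's hierarchy is governed by the local optimality
conditions at the global minimizers. Under the archimedean condition, the
constraint qualification, strict complementarity and second order sufficiency
conditions imply it. Conversely, an exact certificate forces Lagrange
multipliers to exist \cite[Proposition~3.4]{Nie}. We carry both directions
over to \eqref{flag}.

We first explain what the optimality conditions mean here. A \emph{pattern}
$P$ with parts $1,\ldots,m$ is a set of $3$-element multisets of parts. A
coloring $c:V\to\{1,\ldots,m\}$ defines the \emph{blow-up} $G_c$, in which
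$\{u,v,w\}$ is an edge if and only if $\{c(u),c(v),c(w)\}\in P$. If the parts
have weights $x$ in the standard simplex $\Delta$, the edge density of large
blow-ups tends to
\[
\lmd_P(x):=\sum_{(i,j,l):\ \{i,j,l\}\in P}x_ix_jx_l .
\]
A Lagrange multiplier for \eqref{turan} is a constant $\Lambda$ such that, for
all weighted patterns, the edge density is at most $\pi(\cF)$ plus $\Lambda$
times the density of forbidden subgraphs. For the sufficient conditions we use
the following.

\begin{cond}\label{cond}
All blow-ups of the pattern $P$ are $\cF$-free, and:
\begin{itemize}
\item[(a)] (\emph{Second order sufficiency.}) The polynomial $\lmd_P$ has a
unique maximizer $x^*$ on $\Delta$. All $x_i^*$ are positive, and
$\nabla^2\lmd_P(x^*)$ is negative definite on the hyperplane $\sum_iv_i=0$.
\item[(b)] (\emph{Degree stability.}) There is $\eps_0>0$ such that, for large
$n$, every $\cF$-free $3$-graph with $n$ vertices and minimum degree at least
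$(\pi(\cF)-\eps_0)\binom n2$ is a subgraph of a blow-up of $P$.
\end{itemize}
\end{cond}

Item (b) is a standard property in extremal theory (cf.~\cite{LMR}). It plays
the role of strict complementarity: every local change of the optimal blow-up
is either forbidden or loses density to first order.

Let $C_5^-$ be the $3$-graph with edges $123,234,345,451$. We prove the
following two theorems.

\begin{theorem}\label{main1}
For every $k\geq4$ there is $c_k>0$ such that, for all $N\geq3$,
\[
\rho_N(K_k)\ \geq\ 1-\frac{4}{(k-1)^2}+c_kN^{-24}.
\]
There is also $c>0$ such that $\rho_N(K_4^-)\geq\frac27+cN^{-24}$ and
$\rho_N(C_5^-)\geq\frac14+cN^{-24}$ for all $N\geq3$.
\end{theorem}

\begin{theorem}\label{main2}
If Condition~\ref{cond} holds, then $\rho=\pi(\cF)$ is feasible in
\eqref{flag} for all large $N$. In particular, the flag algebra hierarchy has
finite convergence.
\end{theorem}

It is known that $\pi(C_5^-)=1/4$ \cite{LMP,BLLP}. So for $C_5^-$,
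Theorem~\ref{main1} shows that finite convergence fails, without reference to
any conjecture. Pikhurko, Slia\v can and Tyros \cite{PST} showed how to deduce
stability from a suitable flag algebra certificate. Theorem~\ref{main2} goes
in the opposite direction.

Theorem~\ref{main1} is proved by showing that Lagrange multipliers do not
exist at the conjectured values. Theorem~\ref{main2} is proved from the
results of Marshall and Nie on the simplex, together with the method of pure
states. Section~2 collects the tools. Sections~3 and~4 prove
Theorems~\ref{main1} and~\ref{main2}, and Section~5 discusses their scope.

\section{Preliminary}

\subsection{Notation}
We write $[m]=\{1,\ldots,m\}$, and $\one[\cdot]$ for an indicator. The induced
subgraph of $G$ on $V$ is $G[V]$. A function on $\Omega_V$ is also viewed as a
function on $\Omega_{V'}$ for $V'\supseteq V$, by restriction. For a vector
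$x$ and a set $Z$ of indices, $x^Z=\prod_{i\in Z}x_i$. The letter $C$ denotes
a positive constant that may change from line to line.

\subsection{The flag algebra}
Take all real functions on the sets $\Omega_V$, with $V\subset\N$ finite.
Identify two of them if they have the same symmetrization on some finite
vertex set. To form the product $g\cdot g'$ of two classes, relabel $g$ and
$g'$ so that they depend on disjoint vertex sets, and multiply them pointwise.
The result is a commutative $\re$-algebra $\cA$, the flag algebra of
\cite{Raz07}. For $g\in\cA$ we write $g^2=g\cdot g$.

Let $\cC\subset\cA$ be the cone of sums of squares \eqref{square}. Then
$\rho-e\in\cC$ if and only if $\rho$ is feasible in \eqref{flag} for all large
$N$. The product of two squares on disjoint vertex sets is a square, so
$\cC\cdot\cC\subseteq\cC$. The choice $S=\emptyset$ gives $g^2\in\cC$. Since
$\cC$ contains the nonnegative functions, it is \emph{archimedean}: for each
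$g\in\cA$ we have $C\pm g\in\cC$ for some $C$.

We use one result of Razborov \cite[Theorem~3.3]{Raz07}. Let
$\Phi:\cA\to\re$ be an algebra homomorphism that is nonnegative on the
nonnegative functions. Then there are $\cF$-free $3$-graphs $G_n$, whose
orders tend to infinity, such that each $\Phi(g)$ is the limit of the average
of $g$ over random labelings of $G_n$. We call such $\Phi$ a \emph{limit}.
Clearly, $\Phi(e)\leq\pi(\cF)$ for every limit.

\subsection{Polynomials on a simplex}
Let $M\subset\re[x_1,\ldots,x_m]$ be the set of polynomials
\[
\sigma_0+x_1\sigma_1+\cdots+x_m\sigma_m+(x_1+\cdots+x_m-1)\,\phi,
\]
where the $\sigma_i$ are sums of squares of polynomials and $\phi$ is
arbitrary. The following is a special case of \cite[Theorem~9.5.3]{Mar} and
\cite[Theorem~3.1]{Nie}.

\begin{theorem}[Marshall, Nie]\label{MN}
Let $p$ be a polynomial that is nonnegative on $\Delta$ and has a single zero
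$x^*$ there. Suppose that all $x_i^*>0$ and that $\nabla^2p(x^*)$ is positive
definite on $\sum_iv_i=0$. Then $p\in M$.
\end{theorem}

We also need Markov's inequality \cite{Wil}. For each convex body $\Sigma$
there is $C$ such that every polynomial $h$ of degree at most $N$ satisfies
\begin{equation}\label{markov}
\max_\Sigma|\partial_ih|\leq CN^2\max_\Sigma|h|.
\end{equation}

\subsection{Pure states}
Fix $u\in\cC$, and let
\begin{equation}\label{ideal}
I:=\{g\in\cA:\ Cu\pm g\in\cC\text{ for some }C\}.
\end{equation}
This is an ideal. Indeed, if $1\pm a\in\cC$ and $Cu\pm g\in\cC$, then
\[
2(Cu\pm a\cdot g)=(1+a)\cdot(Cu\pm g)+(1-a)\cdot(Cu\mp g)\in\cC .
\]
A \emph{state} is a linear map $\varphi:I\to\re$ that is nonnegative on
$I\cap\cC$ and has $\varphi(u)=1$. It is \emph{pure} if it is an extreme point
of the set of states.

\begin{theorem}[Effros, Handelman, Shen {\cite[Theorem~1.4]{EHS}}]\label{EHS}
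If $g\in I$ and $\varphi(g)>0$ for every pure state $\varphi$, then $g\in\cC$.
\end{theorem}

The use of pure states for sums of squares is due to Burgdorf, Scheiderer and
Schweighofer \cite{BSS}; see also \cite{SV}. The next lemma is theirs.

\begin{lemma}\label{mult}
For each pure state $\varphi$ there is a limit $\Phi$ such that
$\varphi(a\cdot g)=\Phi(a)\varphi(g)$ for all $a\in\cA$ and $g\in I$.
\end{lemma}
\begin{proof}
Put $\Phi(a)=\varphi(a\cdot u)$. If $a$ and $1-a$ lie in $\cC$, then $\varphi$
is the sum of the nonnegative functionals $g\mapsto\varphi(a\cdot g)$ and
$g\mapsto\varphi((1-a)\cdot g)$. By purity, the first one is
$\Phi(a)\varphi$. Such elements $a$ span $\cA$, so the formula holds for all
$a$. It shows that $\Phi$ is a homomorphism, and $\Phi\geq0$ on $\cC$ because
$u\in\cC$.
\end{proof}

\section{Lagrange Multipliers and Tur\'an's Problem}

In this section we prove Theorem~\ref{main1}. We first show that a certificate
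of order $N$ gives a Lagrange multiplier of size $O(N^8)$. We then construct
patterns that gain density of order $t^3$ over the conjectured value, while
they violate the constraint only to order $t^4$.

\subsection{A necessary condition}
The use of Markov's inequality in the next proof follows Stengle \cite{Ste}.

\begin{prop}\label{necessary}
Let $P$ be a pattern with weights $x\in\Delta$. Let $Z_1,\ldots,Z_l$ be sets
of four parts each, whose union has at most eight parts and total weight less
than $1$. Suppose that a blow-up of $P$ is $\cF$-free whenever it leaves some
part of each $Z_j$ empty. Then, for an absolute constant $C$ and all $N\geq3$,
\[
\lmd_P(x)\ \leq\ \rho_N(\cF)+CN^8\sum_{j=1}^l x^{Z_j}.
\]
\end{prop}

\begin{proof}
Let $\rho$ be feasible in \eqref{flag}. Then $\rho\geq0$, and we may assume
$\rho\leq1$. Number the parts so that $Z_1\cup\cdots\cup Z_l=[s]$, and let
$x_0>0$ be the total weight of the other parts. Introduce variables
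$y=(y_0,\ldots,y_s)$. Give weight $y_i$ to the part $i\leq s$, and weight
$y_0x_i/x_0$ to the part $i>s$. Let $\lmd(y)$ be the value of $\lmd_P$ at
these weights, and put
\[
|y|=y_0+\cdots+y_s,\qquad R(y)=\rho|y|^N-\lmd(y)|y|^{N-3}.
\]
Then $|R|\leq1$ on $\Sigma:=\{y\geq0,\ |y|\leq1\}$.

Let $\fa$ be the ideal generated by the monomials $y^{Z_j}$. Call
$W\subseteq\{0,\ldots,s\}$ \emph{allowed} if it contains no $Z_j$. For a
polynomial $p$, let $p_W$ be obtained by setting the variables outside $W$ to
zero. If $p\in\fa$ and $W$ is allowed, then $p_W=0$.

\emph{Step 1: a polynomial identity.}
For a coloring $c$ of a finite set, let $w(c)$ be the product of the weights
of the colors of its elements. This is a nonnegative multiple of a monomial in
$y$. If $w(c)\notin\fa$, then $G_c$ is $\cF$-free. Extend the functions $g$ in
the squares of the certificate by zero to the $3$-graphs that are not
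$\cF$-free. Evaluate both sides of \eqref{flag} at $G_c$, multiply by $w(c)$,
and sum over all colorings $c$ of $[N]$. The two sums agree modulo $\fa$, and
they are not affected by the symmetrization. The left side gives $R$. A square
\eqref{square} gives
\[
|y|^{N-|S|-2|T|}\sum_{a}w(a)\Big(\sum_{a'}w(a')\,g(G_{a\cup a'})\Big)^2,
\]
where $a$ runs over the colorings of $S$, and $a'$ over those of $T$.
Expanding the power of $|y|$, we get
\begin{equation}\label{polyid}
R\equiv\tau:=\sum_\nu y^{\alpha_\nu}\gamma_\nu^2\pmod\fa
\end{equation}
with polynomials $\gamma_\nu$ and with all terms of degree $N$. Delete from
$\gamma_\nu$ every monomial $y^\beta$ with $y^{\alpha_\nu+\beta}\in\fa$. This
preserves \eqref{polyid}.

\emph{Step 2: $\tau$ is bounded on $\Sigma$.}
Fix a term $y^\alpha\gamma^2$, and let $A$ be the support of $\alpha$. For $B$
disjoint from $A$, consider the monomials of $\gamma$ whose support outside
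$A$ is exactly $B$. By inclusion and exclusion, their sum is
\[
\sum_{B'\subseteq B}(-1)^{|B\setminus B'|}\gamma_{A\cup B'}.
\]
After the deletion in Step~1, it is zero unless $A\cup B$ is allowed. So
$\gamma$ is a linear combination, with coefficients bounded by $2^9$, of the
$\gamma_W$ with $W$ allowed and $W\supseteq A$. For such $W$ we have
$(y^\alpha)_W=y^\alpha$. By the Cauchy--Schwarz inequality,
\[
y^\alpha\gamma^2\leq C\sum_{W\text{ allowed}}(y^\alpha\gamma^2)_W
\qquad(y\geq0).
\]
Sum over all terms and use $\tau_W=R_W$. This gives $0\leq\tau\leq C$ on
$\Sigma$, with an absolute constant $C$.

\emph{Step 3: the remainder.}
The polynomial $h=R-\tau$ lies in $\fa$, has degree at most $N$, and is
bounded by $C$ on $\Sigma$. Write $h=\sum_Bh^B$, where $h^B$ collects the
monomials with support exactly $B$. By inclusion and exclusion again,
$|h^B|\leq C$ on $\Sigma$. If $h^B\neq0$, then $B$ contains some $Z_j$, so
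$h^B$ vanishes whenever a variable in $Z_j$ is zero. Thus $h^B(y)$ is the
integral of its mixed fourth derivative in these variables over the box
$\prod_{i\in Z_j}[0,y_i]$. Four applications of \eqref{markov} give
$|h^B(y)|\leq CN^8y^{Z_j}$ on $\Sigma$. At $y=(x_0,\ldots,x_s)$ we obtain
\[
\rho-\lmd_P(x)=\tau(y)+h(y)\geq-CN^8\sum_jx^{Z_j}.\qedhere
\]
\end{proof}

\subsection{Patterns without multipliers}
We start with the tetrahedron. Fon-der-Flaass \cite{FdF} defined $3$-graphs
from oriented graphs, and Razborov \cite{Raz11} described Kostochka's extremal
examples \cite{Kos} in these terms, with arcs directed by the sign of a sum of
heights. We use the same rule. The changes are that the three classes have
unequal weights and that some sums of heights are zero.

\begin{lemma}\label{K4}
For $0<t\leq1/24$ there is a pattern with weights $x$ such that
\[
\lmd_P(x)=\frac59+\frac32t^3 .
\]
For $\cF=\{K_4\}$ it satisfies the hypotheses of
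Proposition~\ref{necessary}, with two sets $Z_1,Z_2$ whose parts have weight
at most $2t$.
\end{lemma}

\begin{proof}
Take eight blocks, each with a class in $\Z/3\Z$, a height and a weight, as in
the table. The last row will be explained below.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccccccc}
\text{block}&B_0&B_1&B_2&D&E_0&E_1&F_0&F_1\\ \hline
\text{class}&0&1&2&2&0&1&0&1\\
\text{height}&-1&-1&-1&2&3&-3&-3&3\\
\text{weight}&\frac13-6t&\frac13-6t&\frac13-4t&2t&4t&4t&3t&3t\\
\text{out-weight}&\frac13&\frac13&\frac13&\frac13&\frac13&\frac13&
\frac13-\frac t2&\frac13-\frac t2
\end{array}
\]
Split each of $E_0,E_1,F_0,F_1$ into two halves of equal weight, numbered $1$
and $2$. This gives twelve parts. The three classes have weights
$\frac13+t,\ \frac13+t,\ \frac13-2t$.

Let $z$ denote the height. For a vertex $u$ of class $a$ and a vertex $v$ of
class $a+1$, draw the arc $u\to v$ if $z(u)+z(v)<0$, and the arc $v\to u$ if
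$z(u)+z(v)>0$. The sum is zero only between $E_0$ and $E_1$, and between $F_0$
and $F_1$. There we draw $u\to v$ if $u$ and $v$ lie in halves with the same
number, and $v\to u$ otherwise. There are no arcs inside a class. A triple is
an edge if it is not contained in one class and none of its vertices has arcs
to both of the others. This defines the pattern $P$.

The \emph{out-weight} of a vertex is the total weight of its out-neighbors.
For class $a$ and height $z$, it is the weight of class $a+1$ below height
$-z$, plus the weight of class $a-1$ above height $-z$, plus half the weight
of a tied block. For the eight blocks in order, this gives
\begin{gather*}
(\tfrac13-2t)+2t,\qquad(\tfrac13-4t)+4t,\qquad(\tfrac13-3t)+3t,\qquad
3t+(\tfrac13-3t),\\
(\tfrac13-2t)+2t,\qquad(\tfrac13-2t)+2t,\qquad
(\tfrac13-2t)+\tfrac32t,\qquad(\tfrac13-2t)+\tfrac32t,
\end{gather*}
which is the last row of the table. In a triple, at most one vertex has arcs
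to both of the others, and none does if the triple lies in one class. Hence
\begin{align*}
\lmd_P(x)&=1-\Big[2(\tfrac13+t)^3+(\tfrac13-2t)^3\Big]
 -3\Big[\tfrac19(1-6t)+6t(\tfrac13-\tfrac t2)^2\Big]\\
&=1-\big[\tfrac19+6t^2-6t^3\big]-\big[\tfrac13-6t^2+\tfrac92t^3\big]
 =\tfrac59+\tfrac32t^3 .
\end{align*}

Suppose that four vertices of a blow-up span a $K_4$. Each of them has at most
one arc to the other three, so they span at most four arcs. No class contains
three of them, and class sizes $2,1,1$ would give five arcs. So there are two
vertices $u,u'$ in a class $a$ and two vertices $v,v'$ in class $a+1$, and each
has exactly one outgoing arc. We may name them so that
$u\to v\to u'\to v'\to u$. Then
\[
z(u)+z(v)\leq0,\quad z(u')+z(v')\leq0,\quad
z(u')+z(v)\geq0,\quad z(u)+z(v')\geq0 .
\]
The first two sums have the same total as the last two, so all four are zero.
By the rule for ties, the four vertices lie in the four different halves of
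$E_0\cup E_1$, or in those of $F_0\cup F_1$. Let $Z_1$ and $Z_2$ be these two
sets of four parts.
\end{proof}

For $K_5$ we perturb the complete bipartite $3$-graph. The perturbation lets
some pairs of vertices exchange their neighborhood on one side for the other
side. Such pairs also occur in the known extremal examples (cf.~\cite{Kee}).

\begin{lemma}\label{K5}
For $0<t\leq1/24$ there is a pattern with weights $x$ such that
$\lmd_P(x)=\frac34+36t^3$. For $\cF=\{K_5\}$ it satisfies the hypotheses of
Proposition~\ref{necessary}, with three sets $Z_j$ whose parts have weight at
most $6t$.
\end{lemma}

\begin{proof}
The left side has parts $X,U_1,U_2$, of weights $\frac12-7t,\ t,\ 6t$. The
right side has a part $Y$ of weight $\frac12-12t$, and parts $W_1,W_2,W_3$ of
weight $4t$ each. Start with all triples that meet both sides. Add the triples
of type $U_1U_2X$. Delete those of type $U_1U_2Y$ and of the types
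$U_1W_iW_i$, $i=1,2,3$. Then
\[
\lmd_P(x)=\tfrac34+36t^2\big[(\tfrac12-7t)-(\tfrac12-12t)\big]
-9t(4t)^2=\tfrac34+36t^3 .
\]
In a copy of $K_5$, some three vertices lie on the same side, so they have
type $U_1U_2X$. A fourth vertex on the left is impossible, because four
vertices cannot have all their triples of this type. So the other two vertices
are on the right. By the deletions, neither is in $Y$, and they are not in the
same $W_i$. Hence we can take the three sets $\{U_1,U_2,W_i,W_j\}$ with $i<j$.
\end{proof}

We can now prove the first main theorem.

\begin{proof}[Proof of Theorem~\ref{main1}]
Write $\rho^*$ for the value to be exceeded. Suppose that, for all small $t$,
we have a weighted pattern as in Proposition~\ref{necessary} with
$\lmd_P(x)\geq\rho^*+at^3$ and $\sum_jx^{Z_j}\leq a't^4$, where $a,a'>0$ are
fixed. Then
\begin{equation}\label{gap}
\rho_N(\cF)\geq\rho^*+at^3-Ca'N^8t^4 .
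\end{equation}
Taking $t$ to be a small constant times $N^{-8}$ gives
$\rho_N(\cF)\geq\rho^*+cN^{-24}$. By Lemmas~\ref{K4} and~\ref{K5}, this
settles $K_4$ and $K_5$.

Let $k\geq6$, and write $k=k_0+2r$ with $k_0\in\{4,5\}$. Take the pattern for
$K_{k_0}$ and multiply its weights by $(k_0-1)/(k-1)$. Add $r$ new parts of
weight $2/(k-1)$. A triple that meets a new part is an edge unless it is
contained in that part. If the old density is $1-4/(k_0-1)^2+\eta$, the new
one is
\[
1-\frac{4(k_0-1)+8r}{(k-1)^3}+\Big(\frac{k_0-1}{k-1}\Big)^3\eta
=1-\frac4{(k-1)^2}+\Big(\frac{k_0-1}{k-1}\Big)^3\eta .
\]
A copy of $K_k$ has at most two vertices in each new part, so it contains a
copy of $K_{k_0}$ in the old parts. The same sets $Z_j$ therefore work, and
\eqref{gap} holds.

It remains to treat $F=K_4^-$ and $F=C_5^-$. For $K_4^-$, let $H$ be the
$3$-graph of \cite{FF}, which has six vertices and ten edges, and in which any
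four vertices span at most two edges. For $C_5^-$, let $H$ be a single edge.
In both cases the blow-ups of $H$ are $F$-free, and so are the blow-ups of a
single edge. Any two edges of $F$ are joined by a chain of edges in which
consecutive ones share two vertices. An edge inside a part shares at most one
vertex with an edge of the blow-up. So a blow-up of $H$ stays $F$-free when
arbitrary $F$-free $3$-graphs are placed inside its parts.

Let $H$ have $n$ vertices. Its balanced blow-up, iterated to depth $L$, has
density $\rho^*(1-n^{-2L})$, where $\rho^*=6|E(H)|/(n^3-n)$ equals $2/7$ or
$1/4$. Choose a cell at depth $j$ with $1\leq j\leq L$; its weight is
$t=n^{-j}$. Replace the content of this cell by the balanced blow-up of $K_4$,
which has density $3/8$. The new pattern has density at least
\[
\rho^*(1-n^{-2L})+(\tfrac38-\rho^*)t^3 .
\]
Let $Z_1$ consist of the four new parts. If one of them is empty, the cell
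contains a blow-up of an edge, so the whole blow-up is $F$-free. Apply
Proposition~\ref{necessary} and let $L\to\infty$. This gives \eqref{gap} for
all $t=n^{-j}$, which is enough.
\end{proof}

\section{Optimality Conditions and Finite Convergence}

In this section we prove Theorem~\ref{main2}. Assume Condition~\ref{cond}, and
put $\pi=\pi(\cF)$ and $f=\pi-e\in\cA$. We must show that $f\in\cC$.

\subsection{The optimal blow-up}
For a function $g$ on $\Omega_V$, define the polynomial
\[
\widehat g(x)=\sum_{c:V\to[m]}g(G_c)\prod_{v\in V}x_{c(v)} .
\]
Then $\Phi^*(g):=\widehat g(x^*)$ is the limit given by the optimal blow-ups.

\begin{lemma}\label{unique}
We have $\lmd_P(x^*)=\pi$, and $\Phi^*$ is the only limit that vanishes at
$f$.
\end{lemma}
\begin{proof}
Take $\cF$-free $3$-graphs with $n\to\infty$ vertices and density tending to
$\pi$. Repeatedly delete a vertex that violates the degree bound of
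Condition~\ref{cond}(b) in the current $3$-graph. Only $o(n)$ vertices are
deleted, because $\delta n$ deletions would leave a density that exceeds $\pi$
by a constant. What remains is a subgraph of a blow-up, with some part
proportions $x$. So $\pi-o(1)\leq\lmd_P(x)\leq\lmd_P(x^*)\leq\pi$. It follows
that $x\to x^*$ and that only $o(n^3)$ edges of the blow-up are missing.
\end{proof}

Let $L_i$ be the set of multisets $\{j,l\}$ with $\{i,j,l\}\in P$. Its weight
at $x^*$ is $\frac13\partial_i\lmd_P(x^*)$. By the first order optimality
condition and Euler's formula, this weight is $\pi$ for every $i$. If
$L_i=L_j$ with $i\neq j$, then $\lmd_P$ does not change when weight moves from
$i$ to $j$, against the uniqueness of $x^*$. Since all $x_i^*>0$, we conclude
that
\begin{equation}\label{links}
L_i\cap L_j\text{ has weight less than }\pi\quad(i\neq j).
\end{equation}
An \emph{anchor} is a blow-up $G_c$ with at least $3m$ vertices in each part.
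For each anchor we fix one such coloring $c$.

\begin{lemma}\label{rigid}
Let $G_c$ be an anchor, and let $\kappa$ be a coloring that maps each of its
edges into $P$. Then $\kappa=\alpha\circ c$ for an automorphism $\alpha$ of
$P$, and $\alpha$ preserves $x^*$.
\end{lemma}
\begin{proof}
In each part $i$, choose three vertices with the same value $\alpha(i)$ of
$\kappa$. Then $\alpha$ maps $P$ into $P$, so the image of the weights $x^*$
under $\alpha$ is again a maximizer. It must be $x^*$. Hence $\alpha$ is onto,
and it is an automorphism. For any vertex $v$ in part $i$, the edges formed by
$v$ and the chosen vertices show that $L_{\alpha(i)}\subseteq L_{\kappa(v)}$.
By \eqref{links}, $\kappa(v)=\alpha(i)$.
\end{proof}

So if a blow-up $G$ contains an anchor $G[T]$, the coloring of the anchor
extends uniquely to a coloring that defines $G$. The color of a vertex $v$ is
determined by $G[T\cup\{v\}]$.

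Put $n_0=3m^2+2m+1$. A set $K$ of $n_0$ vertices is \emph{bad} in $G$ if
$G[K]$ is not a blow-up. If $G$ has at least $n_0$ vertices, contains an
anchor and has no bad set, then $G$ is a blow-up. To see this, take an anchor
with $3m^2$ vertices and apply the last paragraph to its union with each
triple. Let $b\in\cA$ be the indicator that $[n_0]$ is bad. Let $J\subset\cA$
consist of the classes of functions, on at least $n_0$ vertices, that vanish
when there is no bad set. A union bound gives
\begin{equation}\label{Jb}
g\in J\quad\Longrightarrow\quad Cb\pm g\in\cC\ \text{ for some }C .
\end{equation}

Next, we transfer certificates from the simplex to $\cA$. Let $\chi$ be the
indicator of a set of anchors on a vertex set $T$. When $\chi=1$, give each
$v\notin T$ a color $c(v)$ by a fixed rule that depends only on
$G[T\cup\{v\}]$. We require the rule to give the true color if
$G[T\cup\{v\}]$ is a blow-up. Define a linear map $p\mapsto\langle p\rangle$
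from polynomials to $\cA$ by
\[
\langle x_{i_1}\cdots x_{i_d}\rangle=\chi\prod_{j=1}^d\one[c(v_j)=i_j],
\]
where $v_1,\ldots,v_d\notin T$ are distinct. This map kills the multiples of
$x_1+\cdots+x_m-1$. It sends $p^2$ and $x_ip^2$ to squares \eqref{square},
whose common vertex set is $T$, or $T$ with one more vertex. Therefore
\begin{equation}\label{transfer}
\langle p\rangle\in\cC\quad(p\in M),\qquad
\chi\cdot g-\langle\widehat g\rangle\in J\quad(g\in\cA).
\end{equation}
The second relation holds because both functions vanish when $\chi=0$, and
they agree on blow-ups.

\subsection{Strict complementarity}
The next proposition says that $f$ increases to first order in every direction
that leaves the family of blow-ups.

\begin{prop}\label{strict}
Let $I$ be an ideal of $\cA$ that contains $J$ and $f$. Let
$\varphi:I\to\re$ be linear and nonnegative on $I\cap\cC$, with
\begin{equation}\label{indep}
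\varphi(a\cdot g)=\Phi^*(a)\varphi(g)\qquad(a\in\cA,\ g\in I).
\end{equation}
If $\varphi(b)>0$, then $\varphi(f)>0$.
\end{prop}

\begin{proof}
On any finite vertex set, give each $3$-graph $G$ with a bad set the mass
$\mu(G)=\varphi(\one_G)\geq0$. These finite measures are invariant under
relabeling, and $\varphi(g)=\int g\,d\mu$ for the functions $g$ that define
$J$. By \eqref{indep}, $\varphi(b\cdot b)=0$. Thus
\begin{equation}\label{null}
\text{$\mu$-almost no $3$-graph has two disjoint bad sets.}
\end{equation}
By \eqref{links}, we can fix $0<\eps<\eps_0$ such that each $L_i\cap L_j$ with
$i\neq j$ has weight less than $\pi-\eps$. Let $T$ be a set of $t$ vertices,
disjoint from $[n_0]$. All error terms below refer to $t\to\infty$.

\emph{Step 1: coloring the vertices.}
Call $G[T]$ \emph{typical} if it is an anchor whose part sizes are within
$t^{2/3}$ of $tx_i^*$. By Lemma~\ref{rigid}, this does not depend on the
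coloring. Let $\chi$ be the indicator of this property. Then
$\theta:=\Phi^*(\chi)\to1$. For $v\notin T$, let $d_T(v)$ be the fraction of
pairs in $T$ that form an edge with $v$. Call $v$ \emph{low} if $\chi=1$ and
$d_T(v)<\pi-\eps$, and let $\ell_v$ be the indicator of this event. For large
$t$ a blow-up has no low vertex, so $\ell_v\in J$.

Suppose $\chi=1$, and add to $T$ at most three vertices that are not low. The
induced $3$-graph meets the degree bound of Condition~\ref{cond}(b). So it has
a coloring that maps all its edges into $P$, and by Lemma~\ref{rigid} we may
assume that this coloring extends that of $T$. If an added vertex $v$ gets the
color $i$, then all pairs in $T$ that form an edge with $v$ have their colors
in $L_i$. By the choice of $\eps$, this holds for only one $i$, which we call
$c(v)$. For a low vertex, put $c(v)=1$. This is a rule of the kind required
for \eqref{transfer}. Define
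\[
D=\chi\,\big(\one[\{c(1),c(2),c(3)\}\in P]-e\big),\qquad
D_+=D\,(1-\ell_1)(1-\ell_2)(1-\ell_3),
\]
with pointwise products. Both lie in $J$, and we have just shown that $D_+$
takes only the values $0$ and $1$. We have
$\chi\cdot f=\langle\pi-\lmd_P\rangle+D$, and $\pi-\lmd_P\in M$ by
Theorem~\ref{MN}. Hence
\begin{equation}\label{s1}
\theta\varphi(f)\geq\int D\,d\mu .
\end{equation}
If $\chi=1$ and $[n_0]$ is bad, then $[n_0]$ contains a low vertex or a triple
at which $D_+=1$. So
\begin{equation}\label{s2}
\theta\varphi(b)\leq n_0\int\ell_1\,d\mu+\binom{n_0}3\int D_+\,d\mu .
\end{equation}

\emph{Step 2: a low vertex lies in many bad sets.}
Suppose that the vertex $1$ is low. For each $i$, at least a fraction
$\eps/2$ of the pairs in $T$ have their colors in $L_i$ but form no edge with
$1$. Consider an $n_0$-subset of $T\cup\{1\}$ that contains $1$, one such pair
for each $i$, and $3m$ vertices of each part. It is bad, since no color is
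possible for $1$. Thus a fraction at least $\beta>0$ of the $n_0$-subsets of
$T\cup\{1\}$ through $1$ are bad, where $\beta$ does not depend on $t$. This
has two consequences.

First, for large $t$, any $n_0$-set that avoids $1$ is disjoint from one of
these bad sets. By \eqref{null}, for almost every $G$ with $\ell_1=1$, the
$3$-graph $G-1$ is a blow-up. In particular no other vertex is low, and
\begin{equation}\label{s3}
\int D\,d\mu=\int D_+\,d\mu+3\int\ell_1D\,d\mu .
\end{equation}
Second, fix an $n_0$-set $K$ with $1\in K\subset T\cup\{1\}$. If $g\geq0$ is
invariant under the permutations of $T$, averaging over them gives
\begin{equation}\label{s4}
\int\ell_1\,g\,d\mu\leq\beta^{-1}\int\one[K\text{ is bad}]\,g\,d\mu .
\end{equation}
In particular, $\int\ell_1\,d\mu\leq\varphi(b)/\beta$ is bounded.

\emph{Step 3: a low vertex loses density.}
Let $T'$ be a set of $t$ new vertices. Let $p$ be the fraction of pairs
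$\{v,w\}\subset T'$ with $\{c(1),c(v),c(w)\}\in P$. Replace $\{2,3\}$ by each
pair in $T'$ and average. We get
\[
\int\ell_1D\,d\mu=\int\ell_1\,\big(p-d_{T'}(1)\big)\,d\mu .
\]
By \eqref{indep}, the event that $\ell_1=1$ and $G[T']$ is not typical has
measure $(1-\theta)\int\ell_1\,d\mu=o(1)$. If $G[T']$ is typical and $G-1$ is
a blow-up, then $c$ has color proportions $x^*+o(1)$ on $T'$, by
Lemma~\ref{rigid}, and so $p=\pi+o(1)$. Hence we may replace $p$ by $\pi$,
with an error $o(1)$.

The measure $\one[K\text{ is bad}]\,\mu$ has total mass $\varphi(b)$, and it
is invariant under the permutations of $(T\cup T')\setminus K$. Expand
$(d_T(1)-d_{T'}(1))^2$ into products of two edge indicators. All but a
fraction $O(1/t)$ of these involve two disjoint pairs outside $K$. Such
products all have the same integral, so they cancel up to $O(1/t)$. The
integral of the square is therefore $O(1/t)$. By \eqref{s4} and the
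Cauchy--Schwarz inequality, we may also replace $d_{T'}(1)$ by $d_T(1)$. This
gives
\begin{equation}\label{s5}
\int\ell_1D\,d\mu=\int\ell_1\,\big(\pi-d_T(1)\big)\,d\mu+o(1)
\geq\eps\int\ell_1\,d\mu-o(1).
\end{equation}

Combining \eqref{s1}, \eqref{s3}, \eqref{s5} and \eqref{s2}, and letting
$t\to\infty$, we get
\[
\varphi(f)\geq\min\Big\{\frac{3\eps}{n_0},\ \binom{n_0}3^{-1}\Big\}\,
\varphi(b)>0 .\qedhere
\]
\end{proof}

It remains to pass from this local information to a global certificate.

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $|T|=3m^2$, and let $\chi$ be the indicator that $G[T]$ is an anchor. Give
$v\notin T$ its true color if $G[T\cup\{v\}]$ is a blow-up, and the color $1$
otherwise. Put
\[
\theta=\Phi^*(\chi)>0,\qquad h=\chi-\theta,\qquad
q=\big\langle\|x-x^*\|_2^2\big\rangle,\qquad u=b+q+f^2+h^2 .
\]
The four summands of $u$ lie in $\cC$, and $\Phi^*$ vanishes at each of them;
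for $q$ this uses Lemma~\ref{rigid}. Let $I$ be the ideal \eqref{ideal}. It
contains $J$, by \eqref{Jb}.

On $\Delta$, the polynomials $\widehat f$ and $\widehat h^{\,2}$ vanish to
second order at $x^*$. By Theorem~\ref{MN} and Condition~\ref{cond}(a), the
set $M$ contains
\[
C\|x-x^*\|_2^2\pm\widehat f,\qquad C\|x-x^*\|_2^2-\widehat h^{\,2},\qquad
\widehat f-\delta\|x-x^*\|_2^2
\]
for large $C$ and small $\delta>0$. So \eqref{transfer} gives
\begin{equation}\label{local}
Cq\pm\chi\cdot f,\quad Cq-\chi\cdot h^2,\quad\chi\cdot f-\delta q
\quad\in\quad\cC+J .
\end{equation}
In particular $\chi\cdot f\in I$. Also $h\cdot f\in I$, since
$f^2+h^2\pm2h\cdot f\in\cC$. Hence $f=(\chi\cdot f-h\cdot f)/\theta\in I$.

By Theorem~\ref{EHS}, it is enough to show that $\varphi(f)>0$ for every pure
state $\varphi$. Let $\Phi$ be the limit given by Lemma~\ref{mult}. Then
$\Phi(f)=\varphi(f\cdot u)=\Phi(u)\varphi(f)$. If $\Phi(u)>0$, then
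$\Phi\neq\Phi^*$, so $\Phi(f)>0$ by Lemma~\ref{unique}, and $\varphi(f)>0$.

If $\Phi(u)=0$, then $\Phi(f)=0$ and $\Phi=\Phi^*$. When $\varphi(b)>0$, we
apply Proposition~\ref{strict}. When $\varphi(b)=0$, the state vanishes on
$J$, and \eqref{local} gives
\[
\theta\varphi(h^2)\leq C\varphi(q),\qquad
\theta\varphi(f)\geq\delta\varphi(q).
\]
Since $\varphi(f^2)=\Phi^*(f)\varphi(f)=0$ and $\varphi(u)=1$, the first
inequality forces $\varphi(q)>0$. The second one then gives $\varphi(f)>0$.
\end{proof}

\begin{exm}\label{fano}
Let $\cF$ consist of the Fano plane. De Caen and F\"uredi \cite{dCF} proved
that $\pi(\cF)=3/4$. Take $P=\{112,122\}$. Its blow-ups are the complete
bipartite $3$-graphs, which contain no Fano plane. On $\Delta$ we have
$\lmd_P=3x_1(1-x_1)$, so Condition~\ref{cond}(a) holds. F\"uredi and
Simonovits \cite{FS} proved that, for some $\eps_0>0$, every large Fano-free
$3$-graph with minimum degree at least $(\frac34-\eps_0)\binom n2$ is
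bipartite. This is Condition~\ref{cond}(b). So $\rho_N(\cF)=3/4$ for all large
$N$, and the theorem of de Caen and F\"uredi has a plain flag algebra proof.
\qed
\end{exm}

\section{Some discussions}

Theorem~\ref{main1} does not disprove \eqref{conj}. It says that, for each
$k$, either the conjecture is false or the hierarchy \eqref{flag} has no
finite convergence. In both cases, no computation of \eqref{flag} can prove
it. The reason can be stated without semidefinite programming. By
Lemma~\ref{K4}, for small $\eta>0$ there are large $3$-graphs with edge
density tending to $\frac59+\eta$ in which the density of tetrahedra is only
$O(\eta^{4/3})$. So any argument that would make this density grow linearly in
$\eta$ must fail.

The theorem concerns the plain method. It does not cover Razborov's
differential method \cite{Raz07}, which adds constraints valid only for
extremal sequences, such as the equality of all degrees. Our patterns are not
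required to satisfy these constraints. Nor does it cover proofs that combine
an inexact bound with a stability argument, which is how $\pi(C_5^-)=1/4$ was
obtained \cite{LMP,BLLP}. A flag algebra proof of \eqref{conj} needs some
ingredient beyond \eqref{flag}.

The Fano plane and $K_5$ show the role of strict complementarity. In both
problems the complete bipartite pattern has density $3/4$ and satisfies the
second order sufficiency condition. The hierarchy reaches $3/4$ for the first
problem, which is degree stable, and it never does for the second.

Two quantitative questions remain. We have not tried to optimize the exponent
$24$, and we do not know the true rate of convergence for $K_4$. Also, the
proof of Theorem~\ref{main2} gives no bound on the order $N$, because
Theorem~\ref{EHS} is not effective. It would be interesting to find the
smallest exact order in Example~\ref{fano}.

\end{document}
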